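# A polynomial-time approximation scheme for minimum Manhattan networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Manhattan network for a planar point set is a union of axis-parallel segments that contains an ℓ₁-shortest path between every two of the points. Equivalently, it is a subsetwise distance preserver in a grid. Finding a shortest such network is strongly NP-hard, and the best established approximation ratio has been 2. We give a deterministic polynomial-time approximation scheme.

## 1. Introduction

Let T be a set of n points in the plane, called *terminals*. A *Manhattan network* for T is a union of horizontal and vertical segments in which every two terminals are joined by a path that is monotone in both coordinates. The minimum Manhattan network problem asks for one of least total length, OPT.

**Previous results.** Gudmundsson, Levcopoulos and Narasimhan [11] introduced the problem in 1999 and obtained ratio 4. The ratio was lowered to 3 [4], and then to 2 by Chepoi, Nouioua and Vaxès [5], by Nouioua [15], and by Guo, Sun and Zhu [12]. A ratio of 1.5 was announced in [16], but Fuchs and Schulze [10] gave a counterexample to a step of that argument.

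Chin, Guo and Sun [6] proved strong NP-hardness, so there is no fully polynomial scheme unless P = NP. In three dimensions there is no polynomial-time approximation scheme (PTAS) unless P = NP [14]. Whether the planar problem has a PTAS or is APX-hard has remained open; see [7, 8].

Simonov, Soheil and Verma [17] recently studied minimum subsetwise distance preservers: subgraphs with the fewest edges that preserve all distances between terminals. On grid graphs they gave an exact algorithm with running time $4^{n^2}\,\mathrm{poly}(|G|)$. They asked about the complexity of that case, and whether restricted graph structure helps approximation. By Lemma 3 below, the grid case is the Manhattan network problem, so its NP-hardness follows from [6]. We settle its approximability.

**Theorem 1.** For every fixed ε > 0 there is a deterministic polynomial-time algorithm that, given terminals with rational coordinates, returns a Manhattan network of length at most (1+ε)·OPT.

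**Corollary 2.** The minimum subsetwise distance preserver problem on grid graphs has a PTAS.

No general-position assumption is made.

**Approach.** As in the generating sets of [13] and the strip–staircase decomposition of [5], we reduce feasibility to two kinds of demands. *Escapes* can be merged and patched, so they suit Arora's random dissection [1]. *Wires* cannot be patched. A wire is a possibly long and thin rectangle whose path must switch sides once, and the choice of switch has effects along its whole length. Many horizontal wires may interact with many vertical ones, so the interactions are not planar.

We show that where many wires run in parallel, the effect of their choices is, up to a small error, a sum of local terms (Sections 4–6). Each term involves only wires of comparable width. Such a sum can be treated by exhaustive sampling, as in dense constraint satisfaction [2, 9]. It follows that in some near-optimal network, O(log n) bits describe the choices of all relevant wires crossing the boundary of any dissection square (Sections 7 and 8). A dynamic program then finds such a network. We also use the shifting technique [3].

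## 2. Preliminaries

Fix a power of two m ≥ 4, and put
$$\lambda=m^6,\qquad \Lambda=2^\lambda .$$
We obtain ratio 1+O(1/m). Constants in O(·) are absolute, and those in $O_m(\cdot)$ may depend on m. "Polynomial" means $n^{O_m(1)}$. Logarithms are binary, and n ≥ 2.

Every definition for horizontal objects also applies to vertical ones, with the axes exchanged. Statements for the direction north-east (NE) apply to the other three diagonal directions by reflection.

### 2.1 Reduction to a small grid

The *Hanan grid* consists of the horizontal and vertical lines through the terminals, clipped to their bounding box. The following lemma is standard [11, 17].

**Lemma 3.** A Manhattan network can be converted in polynomial time into one in the Hanan grid that is no longer.

*Proof.* Choose u ∈ (0,1) uniformly. For consecutive terminal coordinates $x_i<x_{i+1}$, send $x\in[x_i,x_{i+1}]$ to $x_i$ if $x<x_i+u(x_{i+1}-x_i)$, and to $x_{i+1}$ otherwise. Clamp values outside the bounding box, and treat y in the same way. Replace each segment by the segment between the images of its ends.

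Terminals are fixed, monotone paths stay monotone, and no segment grows in expectation. There are polynomially many distinct outcomes, and we take the best. ∎

Let D ≤ OPT be the longer side of the bounding box. Round each gap between consecutive distinct coordinates up to a multiple of D/(mn²). The Hanan grid keeps its combinatorial structure and has fewer than 2n² edges, so OPT grows by at most 2D/m. Any solution maps back under a coordinatewise increasing, piecewise linear map that does not increase lengths.

After rescaling, all terminal coordinates are therefore multiples of Λ in [0, 2Λmn²]. Let U be the least power of two with U ≥ 2Λ²mn². From now on a network is a set of unit edges of ℤ². Fix an optimal network N\* in the Hanan grid.

A *unit* is an interval [x, x+1] with x ∈ ℤ. An edge is *inside* a vertex set if both its ends belong to that set.

Choose an origin o uniformly from {0,…,U−1}². For a power of two g ≤ U, the *g-intervals* of the x-axis are the sets $o_x+ig+\{0,\dots,g-1\}$, and likewise for y. A *g-cell* is a product of two g-intervals. A horizontal *g-band* is the product of ℤ with a g-interval. A cell is *occupied* if it contains a terminal. A coordinate range of length s is *cut by the g-grid*, meaning that it meets two g-intervals, with probability at most s/g.

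### 2.2 Wires and escapes

A *row* is a horizontal line containing a terminal. Its *span* is the x-range of its terminals. Two consecutive rows with disjoint spans define a *horizontal wire*, whose *ends* are the closest pair of terminals, one from each row.

The ends of a wire w span a rectangle with horizontal *length* $\ell_w$ and vertical *width* $h_w$. The two horizontal sides of the rectangle are the *sides* of w. A vertical segment joining them is a *rung*.

A horizontal edge of N\* lies in at most two horizontal wire rectangles, and these rectangles have interior-disjoint y-ranges. Summing over both orientations gives
$$\sum_w(\ell_w+h_w)\le 3\,\mathrm{OPT}.\tag{1}$$

For a vertex z, let T(z) be the set of terminals q ≠ z with q ≥ z coordinatewise. If this set is nonempty, its coordinatewise minimum is the *corner* κ(z). For a terminal t with κ(t) = (ξ,υ), put
$$B(t)=[t_x,\xi)\times[t_y,\upsilon).$$
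If B(t) is nonempty, t has an NE *demand*. An *escape* for this demand is an NE-monotone path from t whose last vertex, and no other, lies outside B(t).

If z ∈ B(t), then T(z) = T(t), and so κ(z) = κ(t). Hence **two escapes of the same direction that share a non-final vertex can be spliced there**.

**Lemma 4.** A network is a Manhattan network if and only if it contains

1. the segment between any two consecutive terminals on a horizontal or vertical line;
2. a monotone path between the ends of each wire;
3. an escape for every demand, in all four directions.

*Proof.* Necessity is immediate. For sufficiency, write a→b if the network contains an NE path from a to b. Two NE paths intersect if the x-range of the first contains that of the second and the y-range of the second contains that of the first. We then say that they cross.

Let r be a terminal with κ(r) = (ξ,υ). Let p and q be the first elements of T(r) in the lexicographic orders by (x,y) and by (y,x), respectively. Let p⁻ be the predecessor of p among all terminals in the first order. Then $r_x\le p^-_x\le \xi$ and $p^-_y\le r_y$. The pair p⁻, p is covered by condition 1 or 2, so p⁻→p. Symmetrically, q⁻→q, where $q^-_x\le r_x$ and $r_y\le q^-_y\le\upsilon$.

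The escape from r, or the trivial path if B(r) is empty, ends on x = ξ or on y = υ. By symmetry assume the former. It crosses p⁻→p, so r→p. This last path crosses q⁻→q, so r→q as well.

Now let r ≤ t be distinct terminals. By concatenation, we may assume that their rectangle contains no other terminal. Take p as above. Let v be the last terminal in the (y,x) order with v ≤ t and v ≠ t. The preceding argument, reflected, gives v→t. If p = t or v = r, we are done. Otherwise $p_y>t_y$ and $v_x<r_x$, so r→p and v→t cross, and r→t. Pairs of the other slope are symmetric. ∎

An escape can share an edge with a wire's side in only two ways.

**Lemma 5.** Suppose an edge e of an NE escape from t lies on a side of a horizontal wire w. Then either

- **(base)** κ(t) lies on the upper row of w, and e lies on its lower row; or
- **(end)** t is the upper end of w, and e lies on the row of t.

*Proof.* Let e go from (x,y) to (x+1,y), and let κ(t) = (ξ,υ). Then $t_y\le y<\upsilon$. The wire has an end q with $q_x>x\ge t_x$, so either $q_y\ge\upsilon$ or $q_y<t_y$. In both cases y and $q_y$ are the two consecutive rows of w.

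Since υ and $t_y$ are rows, the first case gives $q_y=\upsilon$ and the second gives $y=t_y$. In the second case, the other end of w is the rightmost terminal of the row of t. That terminal is t, because $\upsilon>t_y$. ∎

## 3. Cables

We maintain a set Z of edges that the solution will be required to contain. Initially it consists of the segments in Lemma 4(1), which lie in N\*. To *buy* a wire is to add a fixed monotone path between its ends to Z and then disregard the wire.

Order the horizontal wires by y, and buy the cheapest residue class of indices modulo m. By (1), this costs O(OPT/m). A horizontal *cable* is a connected component of the remaining horizontal wires, where two wires are adjacent if their rectangles intersect. A cable has fewer than m wires.

The *length* $L_c$ and *width* $h_c$ of a cable c are the horizontal and vertical dimensions of its bounding box. Its *frame* is the union of its wires' sides, and lies on at most m lines. Distinct cables have edge-disjoint frames. Horizontal cables have interior-disjoint y-ranges, so they are ordered from bottom to top.

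### 3.1 Scales

Choose ρ uniformly from {0,…,λ−1}, independently of o. Put $G_k=2^\rho\Lambda^k$ for k ≥ 0. Intervals, bands and cells of size $G_k$ have *level k*. The *children* of a level-k cell are its Λ² subcells of level k−1.

Buy all wires of a cable c if $L_c$ or $h_c$ lies in some interval $[G_k/\lambda^2,\lambda^2G_k]$. For each other cable, define its *level* lev(c) and *reach* rch(c) by
$$G_{\mathrm{lev}(c)-1}<h_c<G_{\mathrm{lev}(c)},\qquad G_{\mathrm{rch}(c)-1}<L_c<G_{\mathrm{rch}(c)} .$$
Also buy c if its y-range is cut by the grid of level lev(c), or if its x-range is cut by the grid of level rch(c). Each cable is bought with probability O((log λ)/λ) = O(1/m).

From now on "cable" means a surviving cable. We have:

**(F1)** A cable lies in one band of level lev(c), and in one occupied cell of level max(lev(c), rch(c)).

**(F2)** A horizontal level-k band contains at most Λ horizontal cables of level k. It meets at most two horizontal cables of higher level.

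A cable is *thin* if lev(c) < rch(c), and *fat* otherwise.

For a thin horizontal cable c, let J(c) be the band of level rch(c)−1 containing it. A unit in the x-range of c is *private* for c if c is the highest or the lowest of the horizontal cables contained in J(c) whose x-range includes that unit. The frame edges of c over private units are also called private. Since bands are nested:

**(F3)** In a level-i band, each unit is private for at most two of the cables in that band with lev(c) ≤ i < rch(c).

A thin cable is *exposed* if it has at least $L_c/m^2$ private units, and *ordinary* otherwise.

### 3.2 States

A *switch path* of a wire goes from one end along a side, crosses one rung, and follows the other side to the other end.

- A *state* of a fat cable chooses a switch path for each wire. Its edge set $X_c$ is the union of these paths.
- For a thin cable, divide each wire lengthwise into m equal parts, and add to Z the rung at the right end of each part. A *state* chooses, for each wire, a switch path through one of these m rungs. Its edge set $X_c$ consists only of the side edges of these paths.

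A fat cable has at most $U^m$ states, and a thin cable has at most $m^m$. The rungs added for a thin cable cost at most $mh_c\le mL_c/\lambda^4$.

Since N\* lies in the Hanan grid, it contains a switch path for every wire. Let a\* be the assignment of states given by these paths, with each switch in a thin cable moved to the nearest permitted rung. Then
$$\mathbb E|Z\setminus N^*|=O(\mathrm{OPT}/m),\qquad \sum_c|X_c(a^*)\setminus N^*|\le 3\,\mathrm{OPT}/m.\tag{2}$$

Call a network *complete* if it contains Z, a state of every cable, and an escape for every demand. By Lemma 4, complete networks are Manhattan networks.

### 3.3 Clusters

Consider the ordinary horizontal cables of level k in one level-k band. Join two of them if their x-ranges meet a common level-k interval. The resulting components are the *clusters* of level k.

The *extent* $I_C$ of a cluster C is the union of the level-k intervals met by its cables. Its *region* is the part of its band over $I_C$. Distinct horizontal clusters of the same level have disjoint regions. Each cluster has at most Λ cables, and
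$$|I_C|\ge\lambda^2G_k,\qquad \sum_C|I_C|\le 6\,\mathrm{OPT}.\tag{3}$$

Put θ = λ log U. An integer x is *heavy* if it lies in the extents of at least θ horizontal clusters, counted over all levels. A horizontal cluster is *heavy* if every integer in its extent is heavy. Other coordinates and clusters are *light*. There are at most 6·OPT/θ heavy coordinates.

**(F4)** Every x lies in the extents of at most 2θ light horizontal clusters.

Indeed, each such extent contains the nearest light coordinate weakly to the left of x, or the nearest one weakly to its right.

## 4. Occupied cells along heavy clusters are cheap

A level-k cell is *active* if it is occupied and lies in the region of a heavy level-k cluster of either orientation. The *marked* cells are the active cells and their occupied children. Let σ be their total side length, counting a cell twice if it plays both roles.

**Lemma 6.** $\mathbb E\,\sigma=O(\mathrm{OPT}/\lambda)$.

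*Proof.* For a power of two g < U, count the pairs (horizontal 2g-band, unit) for which both halves of the band contain a horizontal edge of N\* over that unit. Add the analogous vertical count, and call the total β(g). Put β(g) = 0 for g ≥ U.

For a fixed unit, these pairs are the branching nodes of a binary forest whose leaves are edges of N\*. Hence $\sum_g\beta(g)\le\mathrm{OPT}$. Put $b(g)=\sum_{i\ge0}2^{-i}\beta(2^ig)$. Each power of two equals some $G_k$ with probability 1/λ, so
$$\mathbb E\sum_k b(G_k)\le 2\,\mathrm{OPT}/\lambda.\tag{4}$$

Let V be a union of G-cells, and let π(V) be the total size of its two coordinate projections. For g ≤ G, let p(g) be g times the number of occupied g-cells in V. We claim that
$$p(g)\le \frac gG\,p(G)+12\pi(V)+2b(g).\tag{5}$$

Call an occupied g-cell *extreme* if it is the first or last occupied cell of its horizontal or vertical g-band. At most 2π(V)/g cells in V are extreme.

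For g < G, consider a 2g-cell in V with at least two occupied quarters, none of them extreme. Two of these quarters lie in different g-bands, say horizontal ones. Each of the two bands has terminals both to the left and to the right of the 2g-cell, and N\* joins them within that band. So this cell contributes 2g to β(g).

Thus at most 2π(V)/g + β(g)/(2g) of the 2g-cells in V have several occupied quarters. Each has at most four, so
$$p(g)\le \tfrac12p(2g)+6\pi(V)+\tfrac32\beta(g).$$
Iterating gives (5).

Let $e_k$ be the total size of the extents of the heavy horizontal level-k clusters. Apply (5) with $g=G_k$ and $G=\lambda G_k$, taking V to be the union of the G-cells that meet their regions. By (3), there are at most $e_k/(\lambda^2G_k)$ such clusters. Therefore
$$p(G)\le3e_k,\qquad \pi(V)\le 6\,\mathrm{OPT}/\theta+3e_k/\lambda .$$
Sum (5) over both orientations and the at most log U levels. By (3) and (4), the active cells have expected total side length O(OPT/λ).

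Finally, let $s_k$ be the total side length of the active level-k cells. Apply (5) to their union, with $G=G_k$ and $g=G_{k-1}$. Their occupied children have total side length at most $25s_k+2b(G_{k-1})$. Summing and using (4) finishes the proof. ∎

## 5. Limiting how escapes use cables

This section is used only in the analysis.

**Lemma 7.** There are an edge set $Z_1$ with $\mathbb E|Z_1|=O(\mathrm{OPT}/m)$ and a family E\* of escapes in $N^*\cup Z_1$, one for each demand, with the following property. Suppose an edge $e\notin Z_1$ of the escape from t lies on the frame of a thin cable c. Then e is private for c, or e is inside the cell of level lev(c) containing t.

*Proof.* Before making any random choice, fix escapes in N\*. By splicing, arrange that every vertex has at most one outgoing edge in each of the four families of escapes. We describe two modifications for NE escapes and horizontal cables. The first is applied in all symmetric cases, and then the second.

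*Base contacts.* Let w be a wire in a thin cable of level k. Let $F_w$ be the set of NE escape edges whose tail has its corner on the upper row of w. For each edge of $F_w$ that joins two different level-k cells, follow its escape from the tail to the first non-final vertex z on the lower row of w, if there is one. Flag z for this direction, and add to $Z_1$ the vertical segment from z to the upper row of w.

Now stop each escape at its first non-final vertex flagged for its direction, if there is one, and finish it with a segment added there. The result is still an escape.

Given ρ, an edge joins two level-k cells with probability $1/G_k$, and the added segment has length at most $G_k/\lambda^2$. For a fixed direction and orientation, the sets $F_w$ are disjoint. The expected total cost is therefore at most 8·OPT/λ².

Suppose a retained edge e is in the base case of Lemma 5 for w, and is not inside the level-k cell of t. Then some edge of its escape, no later than e, joins two level-k cells. That edge belongs to $F_w$ and produces a flag no later than the tail of e. This contradicts the retention of e.

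*End contacts.* Suppose an escape from t has an edge in the end case of Lemma 5 for a wire of a thin cable c, and this edge is not private for c. Then a cable above c in J(c) covers the same unit. That cable has a terminal in T(t), so κ(t) lies in J(c).

Replace the whole escape by the vertical segment from t to the row of κ(t), and add this segment to $Z_1$. Its length is at most $G_{\mathrm{rch}(c)-1}\le L_c/\lambda^2$. Each cable causes at most 2m replacements, so their total cost is O(m·OPT/λ²).

By Lemma 5, there are no other contacts. ∎

Let Z⁺ consist of $Z\cup Z_1$ and the following edges:

- **(Z1)** the private frame edges of ordinary cables;
- **(Z2)** the rung edges in the a\*-states of fat cables that lie inside a marked cell, or on the frame of a cable in a heavy cluster;
- **(Z3)** for each marked cell, of level i, the following edges inside it:
  - (a) frame edges of cables with lev(c) > i;
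  - (b) private frame edges of cables with lev(c) ≤ i < rch(c);
  - (c) frame edges of exposed cables with i ∈ {lev(c), rch(c)−1}.

**Lemma 8.** $\mathbb E|Z^+\setminus Z|=O(\mathrm{OPT}/m)$.

*Proof.* Item (Z1) costs at most $L_c/m$ per cable. At most one chosen rung lies over any unit of either axis, so (Z2) costs at most 2σ + 6·OPT/θ. By (F2) and (F3), items (Z3a) and (Z3b) cost O(mσ).

For (Z3c), fix a level-i band. Let M be the set of units covered by its marked level-i cells. Consider the exposed cables in the band with i ∈ {lev(c), rch(c)−1}. A cable with fewer than $L_c/m^2$ units in M costs at most $L_c/m$. Each cable incurs this cost for at most two values of i.

For the remaining cables, take a minimal subfamily whose x-ranges have the same union. It covers each unit at most twice, so the union has at most 2m²|M| units. Every remaining cable has at least $L_c/m^2$ private units in this union. By (F3), the lengths of all remaining cables sum to at most 4m⁴|M|, and their frames have at most 4m⁵|M| edges.

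Thus (Z3c) costs O(OPT/m + m⁵σ). Apply Lemmas 6 and 7, recalling that λ = m⁶. ∎

## 6. The effect of heavy clusters is a sum of local terms

### 6.1 Replacing the inside of a cell

**Lemma 9.** Let S be a cell of side g. Suppose A contains escapes for all demands, and A′ contains escapes for the demands of terminals in S. Take the edges of A not inside S and the edges of A′ inside S. After adding at most 12g edges, this set contains escapes for all demands.

*Proof.* Add the four sides of S. Fix NE escapes in A. If any of them leaves S upward, add the vertical line across S through the rightmost such exit. If any leaves to the right, add the horizontal line across S through the highest such exit. Do the same for the other directions.

Consider an NE demand t whose escape in A meets S, first at u. We try to reach the NE corner of S from t through u. If u ≠ t, then u is on the left or bottom side, and we follow the boundary. If u = t, we follow its escape in A′ to the top or right side, and then follow the boundary. If that escape ends first, the demand is already met.

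If the escape in A ends in S, then the NE corner of S is outside B(t), so our path contains an escape. Otherwise the escape in A leaves S, say upward. The added vertical line is then weakly to the right of u, so our path meets it. Follow that line to the top. Either we have left B(t), or we can splice with the escape in A that exits there. ∎

### 6.2 Local problems

Let Q be an active level-k cell. Its *piece* $P_Q$ is the set of edges inside Q that are not inside an occupied child of Q. Pieces are pairwise disjoint, because a smaller active cell in Q lies in an occupied child. Let P be the union of all pieces.

A cable is *local to Q* if it is contained in Q and is either fat of level k or exposed of reach k. There are $O_m(1)$ such cables. For fat cables this follows from (F2). For exposed cables, (F3) allows at most 2m²Λ in each of the 2Λ bands of level k−1 through Q.

A thin cable that is not local to any active cell is *global*. In particular, all ordinary cables are global. For an assignment a of states to the global cables, let X(a) be the union of their edge sets.

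At most one horizontal and one vertical level-k cluster have Q in their region. Let $X_Q(a)$ be the part of X(a) belonging to these clusters. Define $\varphi_Q(a)$ as the minimum size of a set $Y\subseteq P_Q$ such that
$$Y\ \cup\ Z\ \cup\ X_Q(a)\ \cup\ \{\text{all edges outside }P_Q\}\tag{6}$$
contains a state of each cable local to Q and an escape for each demand of a terminal in Q. Thus $\varphi_Q$ depends on the states of at most two clusters.

**Lemma 10.** $\varphi_Q(a)$ is computable in polynomial time.

*Proof.* Say that a pair of vertices (u,v) *serves* an NE demand t in Q if t and u lie in the same child, t ≤ u ≤ v, and v ∉ B(t). Edges inside occupied children are free. So any monotone u–v path provides an escape for every demand that the pair serves.

In a feasible solution, three connected pairs suffice for each occupied child and direction. For NE, the pair (z,z), with z the NE corner of the child, serves the demands whose escapes end in the child. Among the other escapes starting in the child, take the rightmost one leaving upward and the highest one leaving to the right. For each of these two, pair its last vertex in the child with its final vertex.

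We may therefore enumerate the states of the local cables and all families of at most 12Λ² pairs serving all demands in Q. For each choice, pay for the chosen states. It remains to find a cheapest union of monotone paths joining the pairs, with edge costs 0 or 1.

Do this by a left-to-right dynamic program. For each unit, record the height at which each path crosses it. There are polynomially many records. Two consecutive records, together with the endpoints, determine the vertical edges used between them. ∎

Define
$$\Psi(a)=|X(a)\setminus Z|+\sum_{Q\text{ active}}\varphi_Q(a).$$
An assignment to the global cables is *admissible* if it agrees with a\* outside the heavy clusters.

**Proposition 11.** There is a quantity Δ, depending on ρ and o, with $\mathbb E\Delta=O(\mathrm{OPT}/m)$ and the following property. For every admissible a, there is a complete network N ⊇ X(a) with
$$|N|\le \mathrm{OPT}+\Psi(a)-\Psi(a^*)+\Delta .$$

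*Proof.* Let W consist of the edges of E\* and of the a\*-states of all non-global cables. Put $R=W\setminus(Z^+\cup X(a^*))$. We first show that
$$W\setminus P\subseteq R\cup Z^+\cup X(a),\tag{7}$$
$$W\cap P_Q\subseteq R\cup Z^+\cup X_Q(a^*)\quad\text{for every active }Q.\tag{8}$$

Let $e\in W\setminus(R\cup Z^+)$. Then $e\in X_c(a^*)$ for a global cable c. Since frames are edge-disjoint, e is an edge of E\* or a rung edge of a fat cable.

For (7), suppose e ∉ P. If c is not in a heavy cluster, then e ∈ X(a). Otherwise e is not a rung edge by (Z2), and is not private by (Z1). Lemma 7 places e inside an occupied cell of level lev(c), and this cell is active. As e ∉ P, it is inside an occupied child. Then (Z3a) puts it in Z⁺, a contradiction.

For (8), suppose $e\in P_Q$, where Q has level k. By (Z2), e is an edge of E\*. By (Z3a), lev(c) ≤ k.

- If lev(c) = k, then c is ordinary by (Z3c). Hence $e\in X_Q(a^*)$.
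- If lev(c) < k, then Lemma 7 shows that e is private, since e is inside no occupied cell of level below k. So c is exposed, by (Z1). But rch(c) < k is impossible by (F1), rch(c) = k would make c local, and rch(c) > k is excluded by (Z3b).

This proves (7) and (8). By (8), the set $(R\cup(Z^+\setminus Z))\cap P_Q$ is feasible for $\varphi_Q(a^*)$. Consequently
$$\Psi(a^*)\le|X(a^*)\setminus Z|+|R\cap P|+|Z^+\setminus Z|.\tag{9}$$

Let $Y_Q$ attain $\varphi_Q(a)$, and put
$$N_0=Z^+\cup X(a)\cup(R\setminus P)\cup\bigcup_QY_Q .$$
We make $N_0$ complete by adding at most 14σ edges.

*Cables.* The global cables are already present.

A fat cable that is not local to any cell keeps its a\*-state. Its edges outside P are present by (7). If it has an edge in a level-k piece, then its level exceeds k by (F1). That edge is present by (Z2) or (Z3a).

A cable local to Q takes the state used for $Y_Q$. Its edges in $P_Q$ are present. Its frame edges inside occupied children are present by (Z3a) or (Z3c). We add its rung edges inside those children. Over all local cables this costs at most 2σ.

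*Escapes.* Start with E\*, and process the active cells by decreasing level. For each Q, use Lemma 9 to replace the inside of Q by the edge set (6) with $Y=Y_Q$. Then use Lemma 9 to replace the inside of each occupied child by E\*. The added edges number at most 12σ.

Apart from these added edges, the final set uses only $Y_Q\cup Z\cup X_Q(a)$ in each piece $P_Q$, and only E\* outside P. By (7), all such edges belong to $N_0$.

We obtain a complete network N with
$$|N|\le|Z^+|+|R\setminus P|+\Psi(a)+14\sigma .$$
Combining this with (9) gives
$$|N|-\Psi(a)+\Psi(a^*)\le |Z|+|R|+|X(a^*)\setminus Z|+2|Z^+\setminus Z|+14\sigma .$$
The sets Z, R and $X(a^*)\setminus Z$ are disjoint, and they lie in $N^*\cup Z\cup\bigcup_cX_c(a^*)$. The proposition now follows from (2) and Lemmas 6 and 8. ∎

## 7. Short lists for the heavy clusters

**Proposition 12.** Fix ρ and o. From O(log U) random bits, one can compute in polynomial time

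- for each x, a list of joint states of the heavy horizontal clusters whose extent contains x;
- for each y, such a list for the heavy vertical clusters.

Moreover, there is an admissible assignment â, depending on these bits, whose restrictions occur in all the lists and which satisfies
$$\mathbb E\,\Psi(\hat a)\le\Psi(a^*)+O(\mathrm{OPT}/m).$$

*Proof.* Starting from a\*, we first reassign the heavy horizontal clusters while keeping all other states fixed.

Each $\varphi_Q$ involves at most one horizontal cluster, and frames are disjoint. Hence Ψ is a constant plus a sum of separate terms, one for each heavy horizontal cluster.

Let C be such a cluster, of level k, and fix a reference state $\alpha_0$ of C. For $x\in I_C$, let Q(x) be the level-k cell over x in its region. For a state α of C, put
$$f_\alpha(x)=\frac{\varphi_{Q(x)}(\alpha)-\varphi_{Q(x)}(\alpha_0)}{G_k}$$
if Q(x) is active. Put $f_\alpha(x)=0$ for all other integers x. Up to a constant, the term of C is
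$$\sum_{c\in C}|X_c(\alpha)\setminus Z|+\sum_xf_\alpha(x).\tag{10}$$
The frames of C have at most $m\Lambda G_k$ edges in Q(x), so $|f_\alpha|\le m\Lambda$.

*Samples.* For every power of two s ≤ U and every s-interval I meeting the x-range of T, choose a uniform point $z_I\in I$. We require pairwise independence only among intervals of the same size. To achieve it, index those intervals by distinct elements i of the field with U elements, identified with {0,…,U−1}. Choose two uniform field elements u and v, and set $z_I=\min I+((ui+v)\bmod s)$.

Let $A_I$ be the set of ordinary vertical cables c with $G_{\mathrm{lev}(c)}\le|I|$ whose band of level lev(c) contains the coordinate $z_I$. A cable can belong to $A_I$ only if that band lies over I. It then belongs with probability $G_{\mathrm{lev}(c)}/|I|\le\Lambda h_c/|I|$. Vertical cables have interior-disjoint x-ranges, so
$$\mathbb E|A_I|\le\Lambda .$$
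Let τ be a constant to be chosen below. Discard the sample if $|A_I|>\tau$. This has probability at most Λ/τ.

*Estimates.* For the cluster C, let s be the largest power of two not exceeding $\max(G_k,|I_C|/\tau)$. Estimate $\sum_xf_\alpha(x)$ by $\sum_I s f_\alpha(z_I)$, where I ranges over the undiscarded s-intervals meeting $I_C$. There are at most $3|I_C|/s$ such intervals. Since $s\ge G_k$, Lemma 10 computes $f_\alpha(z_I)$ from the states of the cables in $A_I$.

Without discarding, the estimate is unbiased. It is exact if $s=G_k$. Otherwise $s\le|I_C|/\tau$, and its variance is at most $3(m\Lambda|I_C|)^2/\tau$. Discarding adds expected absolute error at most $3m\Lambda^2|I_C|/\tau$.

The cluster has at most $m^{m\Lambda}$ states. The expected maximum error over its states is therefore at most
$$5m^{m\Lambda+1}\Lambda^2|I_C|/\sqrt\tau .$$
Choose τ so that this is at most $|I_C|/m$.

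Give C the state that minimizes the estimated version of (10), breaking ties by a fixed rule. Its true term increases by at most twice the maximum error. By (3), the expected increase in Ψ is O(OPT/m).

*Lists.* Suppose $x\in I_C$. Since $|I_C|\le2\tau s$, every interval used by C lies within distance 2τs of x. For each s there are O(τ) such intervals, and each undiscarded one involves at most τ cables.

So the new states of *all* heavy horizontal clusters over x are determined by the states of a known set of O(τ² log U) thin vertical cables. Enumerate the states of those cables and apply the rule above. This produces a polynomial list containing the true outcome, without knowledge of a\*.

Finally, keep the new horizontal states fixed and repeat the argument for the heavy vertical clusters, using fresh random bits. ∎

## 8. The dynamic program

Propositions 11 and 12 give a complete network N of expected length (1+O(1/m))·OPT. Fix cable states in N that extend â, and fix its escapes.

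Now choose a **new independent origin**. Dissection cells and intervals in this section refer to the new origin. Cables, clusters, levels and the bands J(c) keep their previous meanings.

Buy every cable c whose x-range or y-range is cut by the new g-grid for some $g>m(L_c+h_c)$. This has probability at most 1/m, so the expected cost is O(OPT/m). Let Z′ be the enlarged set Z.

For a g-cell Q, let 𝒞(Q) be the set of remaining cables whose bounding box meets Q but is not contained in it. Each of these satisfies $L_c+h_c\ge g/m$.

**Lemma 13.** For each cell Q, one can compute a polynomial list of joint states of 𝒞(Q) that contains the joint state used by N.

*Proof.* It suffices to treat horizontal cables.

*Fat cables.* These have $L_c\le\Lambda h_c$, so $h_c\ge g/(2m\Lambda)$. Their y-ranges are interior-disjoint, so there are $O_m(1)$ of them. Enumerate their states.

*Exposed cables.* Fix a power of two s, and consider those with $s\le L_c<2s$. If there are any, then g ≤ 4ms. Their bands J(c) have at most two possible heights, each at least s/Λ. Hence O(mΛ) such bands meet Q.

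Each of these cables has at least s/m² private units, all within a common window of length g+4s = O(ms). By (F3), there are O(m³) such cables per band. Summing over s gives $O_m(\log U)$ cables, each with at most $m^m$ states. Enumerate their states.

*Ordinary cables.* At most four of these meet the lines of the top and bottom sides of Q. Enumerate their states. Every other one has an x-range containing the coordinate of the left or right side. At each of these two coordinates, (F4) gives $O_m(\log U)$ cables in light clusters, whose states we enumerate. For the heavy clusters, use the lists of Proposition 12.

The product of these lists has polynomial size. ∎

Represent the NE escapes by a set F of edges directed up or right. It satisfies the following local conditions:

1. Every terminal with an NE demand has an outgoing edge.
2. If u→v is in F, κ(u) is defined, and v is strictly smaller than κ(u) in both coordinates, then v has an outgoing edge.

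Conversely, any edge set satisfying these conditions contains an escape for every NE demand.

**Lemma 14.** By adding O(|N|/m) edges in expectation and deleting others, we can preserve these conditions and ensure that each of the four escape sets crosses each side of each cell at most m+1 times.

*Proof.* We use Arora's charging argument [1]. Consider F and the cut between heights y and y+1. Suppose t edges of F cross it. Process the dyadic x-intervals in increasing order of size. If an interval contains more than m surviving crossings, call it *crowded* and let only its rightmost crossing survive. There are at most t/m crowded intervals, and they depend only on the x-coordinate of the origin.

A crowded g-interval is *used* if the cut separates two g-bands. This has probability 1/g. For each used interval, add the rightward path at height y from its leftmost original crossing to its rightmost one. Delete all its original crossings except the rightmost. Added edges are never deleted. The expected cost for this cut is at most t/m.

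Treat vertical cuts and the other directions symmetrically, always referring to the original edge sets. The expected total cost is at most 4|N|/m. Every vertex that had an outgoing edge still has one, and so does the head of every added edge. Thus the local conditions hold.

On a horizontal side of a g-cell, all crowded subintervals are used, so at most m original crossings remain. An added vertical edge lies inside some cell, on its rightmost vertical line. If it crosses the side in question, that cell is larger than g. The edge must then be at the rightmost position of the side. This gives at most one further crossing. ∎

**Proof of Theorem 1.** Take as root the square formed by the four U-cells around the new origin. It contains the bounding box of T. Divide it recursively into quarters, down to single vertices.

An *interface* of a cell Q consists of

- a joint state of 𝒞(Q) from the list in Lemma 13;
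- for each of the four directions, at most m+1 directed escape edges crossing each side of Q.

There are polynomially many cells and interfaces. The root has the empty interface.

For each interface, compute the minimum number of edges inside Q in the union of Z′, the cable states and the escape sets. At a single vertex, the interface specifies all incident escape edges. The value is zero if the local conditions hold there, and infinite otherwise.

For a larger cell, enumerate interfaces of its four quarters that agree with each other and with the parent on common cables and edges. Add their values and the number of used edges between different quarters. The interfaces determine that number: a cable using such an edge belongs to 𝒞(·) for both quarters. Take the minimum.

Every edge is counted once, at the smallest cell containing both its ends. Each remaining cable receives one consistent state, since agreement is enforced up to the smallest cell containing its bounding box. By Lemma 4, any solution found is a Manhattan network.

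By Lemmas 13 and 14, the dynamic program considers a solution of expected length (1+O(1/m))·OPT. The random choices are ρ, two origins and the bits of Proposition 12. They have polynomially many joint outcomes. Run the algorithm for all of them and return the shortest network found. The algorithm never needs N\*, a\* or Z⁺.

Taking m = Θ(1/ε) sufficiently large and undoing the rounding proves the theorem. ∎

**Proof of Corollary 2.** Shortest paths in a grid graph are exactly its monotone paths, and the Hanan grid of the terminals is a subgraph of it. Apply Theorem 1 and then Lemma 3. ∎

**Limitations.** The exponent of n is doubly exponential in a power of 1/ε, so the scheme is not practical. We do not know whether running time $f(\varepsilon)\,n^{O(1)}$ is possible. Lemmas 4 and 6 use the requirement that all terminal pairs be connected. The proof therefore does not cover prescribed pairs, for which the best known ratio is O(log n) [8].
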